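\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\Qc}{\mathsf{Q}}
\newcommand{\Rc}{\mathsf{R}}
\newcommand{\ow}{\mathrm{ow}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\wn}[1]{\lvert #1\rvert}
\newcommand{\kms}[1]{[\![#1]\!]}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
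\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\title{Communication with Imperfectly Shared Entanglement:\\
A Polynomial Simulation without Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Prior entanglement can reduce the quantum communication needed to compute a Boolean function, and for
one-way protocols the saving can be exponential. This work asks how much of the saving survives when
the players have an unlimited supply of entangled pairs, but every pair is noisy. We show that at most
a polynomial saving survives, at every positive noise rate. Let $\Psi$ be any bipartite state with
maximal correlation less than $1$. Any (partial) Boolean function that can be computed with $c$ qubits
of interactive communication and arbitrarily many copies of $\Psi$ can be computed with $O(c^7)$
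qubits, public coins and no entanglement. The bound depends on neither the input length nor the number
of copies, and the number of messages is preserved. The previous bound was $2^{O(c)}$. As a
consequence, noisy and noiseless entanglement are exponentially separated, in the one-way model, by a
total Boolean function. The proof combines an invariance principle for communication protocols with a
new fact about noise: after noise is applied, a positive operator is exponentially close to a sum of
squares of low-degree polynomials.
\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Introduction}\label{sec:intro}

Entanglement that is shared in advance can make some communication tasks dramatically cheaper. Suppose
that Alice knows a subspace occupying a $1/q$ fraction of a huge Hilbert space, and wants Bob to hold
the uniform mixture on that subspace. With enough EPR pairs she measures $O(q)$ maximally entangled
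states and tells Bob on which one her measurement succeeded. This takes $O(\log q)$ bits, whatever the
dimension. It is an old question whether such savings matter for computing functions, that is, whether
the entanglement-assisted model of Cleve and Buhrman~\cite{CB97} is much stronger than Yao's model of
quantum communication~\cite{Yao93}. Anselm, Kundu, Lalonde and Nayak~\cite{AKLN26} recently showed that
for one-way protocols it is. They found a total function on $n$-bit inputs that needs $O(\log n)$ bits
with entanglement and $\Omega(n^{1/3})$ qubits without it. For relations with long outputs, Hasegawa,
Le Gall and Modanese~\cite{HLM25} obtain a gap of $0$ versus $\Omega(n)$.

Any protocol with such a large advantage consumes far more entanglement than communication, since
otherwise one player could just prepare the shared state and send half of it. A physical source,
however, produces noisy pairs, and distilling them costs communication in proportion to the number of
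clean pairs obtained. So the players cannot afford to clean up their supply first. Can they get a large
advantage by using the noisy pairs as they are?

The classical counterpart of this question was studied by Canonne, Guruswami, Meka and
Sudan~\cite{CGMS15}. They showed that replacing shared random bits by noisy copies can raise the
communication from $k$ to $2^{\Omega(k)}$, and no further. Their main tool is an invariance principle
for communication protocols. On the quantum side, Qin and Yao~\cite{QY21} and Dong et
al.~\cite{DFNQXY24} showed that noise greatly limits the use of entanglement in nonlocal games, where
there is no communication. Communication complexity with an unlimited supply of noisy pairs was
introduced by Kundu and Lalonde~\cite{KL26}. They separate noisy from noiseless entanglement using a
relation with $n$-bit outputs, for classical messages and for heavy noise (maximal correlation below
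$0.36$). They also point out that the gap between the two resources might be exponential in the input
length, which cannot happen for shared randomness. In the other direction, the best simulation that we
know of for a $c$-qubit protocol with noisy entanglement costs $2^{O(c)}$~\cite{SZ08,KL26}, and it makes
no use of the noise.

We answer the question above in the negative. Our \emph{main result} is that a protocol with $c$ qubits
of communication and any amount of noisy entanglement can be simulated with $\mathrm{poly}(c)$ qubits
and no entanglement at all. This holds for interactive protocols, for partial functions, and for every
source whose maximal correlation is less than $1$. In particular it covers every full-rank state and
all four noise models of~\cite{KL26}, however weak the noise.

Two consequences follow. First, classical communication assisted by any distillable noisy state is
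polynomially equivalent to Yao's model. Second, the function of~\cite{AKLN26} separates noisy from
noiseless entanglement exponentially in the one-way model, even when the noise rate is a small inverse
polynomial in $n$. The next section states these results formally and describes the ideas behind them.

\section{Model, Formal Statement of Results and Main Ideas}\label{sec:model}

All Hilbert spaces are finite-dimensional, $\log$ is to base $2$, and $[N]=\{1,\dots,N\}$. We write
$\cL(X)$ for the operators on $X$ and $\norm{\cdot}_p$ for the Schatten $p$-norm, so that
$\norm{\cdot}_\infty$ is the operator norm.

\subsection{Model}

Let $\Psi$ be a state on $A\otimes B$. In a \emph{$\Psi$-assisted protocol}, Alice and Bob receive
classical inputs, public coins, and the two halves of any finite number of copies of $\Psi$. They
exchange $r\ge1$ quantum messages, whose order and lengths are fixed in advance, and the recipient of
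the last message produces the output. The cost is the total number of qubits sent. An \emph{unassisted}
protocol has the public coins but no copies of $\Psi$.

For a possibly partial Boolean function $f$, let $\Qc^\Psi(f)$ be the least cost of a $\Psi$-assisted
protocol that errs with probability at most $1/3$ on every valid input. Define $\Rc^\Psi(f)$ in the
same way with classical messages, $\Qc(f)$ for unassisted protocols, and $\Qc^*(f)$ and $\Rc^*(f)$ for
protocols with an arbitrary shared state. All costs are taken to be at least $1$. The subscript $\ow$
restricts to one message, sent by Alice.

We restrict $A$ and $B$ to the supports of the marginals $\Psi_A$ and $\Psi_B$, and we write
$\lambda(\Psi)$ for the smallest eigenvalue of either marginal. Noise is measured as follows.

\begin{definition}[Maximal correlation~\cite{Bei13a}]
$\rho(\Psi)$ is the maximum of $\lvert\tr(\Psi(a\otimes b^*))\rvert$ over $a\in\cL(A)$ and
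$b\in\cL(B)$ with $\tr(\Psi_Aa)=\tr(\Psi_Bb)=0$, $\tr(\Psi_Aa^*a)\le1$ and $\tr(\Psi_Bb^*b)\le1$. We
call $\Psi$ \emph{noisy} if $\rho(\Psi)<1$.
\end{definition}

An EPR pair has $\rho=1$. If a state is replaced by the product of its marginals with probability
$\eps$, the result has $\rho\le1-\eps$. Hence every full-rank state is noisy. So are EPR pairs under
the depolarizing, unital, reset and erasure noise of~\cite{KL26}, for nontrivial parameters. We will
use that $\rho(\Psi\otimes\Psi')=\max\{\rho(\Psi),\rho(\Psi')\}$~\cite{Bei13a}.

Call $\Psi$ \emph{distillable} if, for every $\eps>0$, local operations and finitely many classical
bits turn finitely many copies of $\Psi$ into a state within $\eps$ of an EPR pair. From such a state
one gets $c$ nearly perfect pairs with $O_\Psi(c)$ bits~\cite{BDSW96}. Together with teleportation this
gives the last part of the following proposition. The other parts hold by definition.

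\begin{proposition}\label{prop:basic}
For all $\Psi$ and $f$ we have $\Qc^*(f)\le\Qc^\Psi(f)\le\min\{\Qc(f),\Rc^\Psi(f)\}$. If $\Psi$ is
distillable, then $\Rc^\Psi(f)=O_\Psi(\Qc(f))$.
\end{proposition}

\subsection{Problems, Results and Techniques}

\subsubsection{Removing noisy entanglement}

Our main theorem simulates the output distribution of an arbitrary protocol.

\begin{theorem}\label{thm:main}
Let $\Psi$ be noisy, with $\rho=\rho(\Psi)$ and $\lambda=\lambda(\Psi)$, and let $0<\delta<1/2$.
Consider a $\Psi$-assisted protocol with $r$ messages, cost $c$ and an $\ell$-bit output. There is an
unassisted protocol with $r$ messages, sent in the same order and each of
\[
O\!\left(\Big(\frac{c+\ell+\log(1/\delta)}{1-\rho}\Big)^{6}\log\frac2\lambda\right)
\]
qubits, whose output on every pair of inputs is within total variation distance $\delta$ of the
original output. The implied constant is absolute.
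\end{theorem}

\noindent Neither the input length nor the number of copies of $\Psi$ appears in the bound. For Boolean
functions it gives a polynomial converse to Proposition~\ref{prop:basic}.

\begin{theorem}\label{thm:functions}
For every noisy $\Psi$ and every partial Boolean function $f$,
\[
\Qc(f)=O_\Psi\big(\Qc^\Psi(f)^7\big)\qquad\text{and}\qquad
\Qc_\ow(f)=O_\Psi\big(\Qc^\Psi_\ow(f)^6\big).
\]
If $\Psi$ is also distillable, then $\Rc^\Psi(f)$, $\Qc^\Psi(f)$ and $\Qc(f)$ are polynomially related.
\end{theorem}

\subsubsection{Noisy versus noiseless entanglement}

By Theorem~\ref{thm:main}, every lower bound for unassisted protocols extends, with a polynomial loss,
to protocols with noisy entanglement. This gives a gap that is exponential in the input length.

\begin{theorem}\label{thm:separation}
There are total functions $f_n\colon\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ with
$\Rc^*_\ow(f_n)=O(\log n)$ such that, for every noisy $\Psi$,
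\[
\Qc^\Psi_\ow(f_n)=\Omega\!\left(\frac{(1-\rho(\Psi))\,n^{1/18}}{\log^{1/6}(2/\lambda(\Psi))}\right).
\]
\end{theorem}

The state may depend on $n$. For example, the lower bound stays polynomial for EPR pairs depolarized
with probability $n^{-1/20}$. Unlike the separation of~\cite{KL26}, this one is for a Boolean function,
allows quantum messages and holds at every noise rate. On the other hand, theirs allows interaction and
ours does not. For interactive protocols, Theorem~\ref{thm:functions} shows that noisy and noiseless
entanglement are superpolynomially separated exactly when $\Qc$ and $\Qc^*$ are. We do not prove such a
separation here.

\paragraph{Remarks on the proofs.}
We start from the method behind the invariance principle of~\cite{CGMS15}. There a strategy is a point
of a convex set, and the acceptance probability is an inner product of two such points. Noise makes the
points low-degree polynomials. A polynomial can be moved to another probability space with matching
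moments, and then rounded back to a legal strategy. In~\cite{CGMS15} this is done to the players'
inputs, to prove a lower bound. We do it to their shared resource, to build a protocol.

In our setting a strategy is a tree of positive operators $S_w$, one for each partial transcript $w$,
acting on $N$ shared pairs. It is routine that noise makes $S_w$ close to a low-degree polynomial. By
itself this does not help, because the state of the protocol after $w$ is governed by a \emph{square
root} of $S_w$. Suppose, though, that both players had square roots of degree $D$. The shared state
would then be a superposition of states that differ from the initial one on at most $2D$ pairs. All of
it, both halves included, would fit into $O(D\log N)$ qubits. The players could pass this register back
and forth, and they would need no entanglement.

The difficulty is accuracy. A transcript of $k$ bits typically has probability $2^{-k}$, so we need
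error $2^{-\Omega(k)}$ at degree $\mathrm{poly}(k)$. Approximating $\sqrt x$ by a polynomial to that
accuracy takes exponential degree. Our main new step (Theorem~\ref{thm:roots}) gets around this by
spending the noise a little at a time. If $0\le F\le I$, then one small dose of noise gives an operator
$f$ that is nearly of low degree, and
\[
f=f^2+(f-f^2),\qquad 0\le f-f^2\le I/4 .
\]
The first term is a square. The second is again positive and is four times smaller, so we give it the
next dose and repeat. After $m$ doses the remainder is at most $4^{-m}$. Without the fresh noise the
degree would double in every round.

It remains to remove the factor $\log N$. This is the job of the invariance principle
(Theorem~\ref{thm:invariance}). It hashes the $N$ pairs into $2^{O(D)}$ pairs and nearly preserves all
fourth moments of degree-$D$ polynomials. The hashed square roots satisfy the constraints of a protocol
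only approximately, and we round them to exact isometries.

Several ingredients have precedents. Moment matching for low-degree polynomials goes back to
\cite{MOO10}, and it was combined with smoothing and dimension reduction for noisy entanglement in
\cite{QY21,DFNQXY24}. Our hash is a centered form of CountSketch~\cite{CCF02}, used in the spirit of
the dimension reduction for polynomials in~\cite{GKR18}. Low-degree approximations to square roots of
positive matrix functions appear in~\cite{LRS15}, with inverse-polynomial accuracy. To control our
approximations in a $4$-norm we use Stein's interpolation argument for semigroups~\cite{Ste70} and a
conformal change of the noise parameter, as in~\cite{EI20}.

\paragraph{Organization of the paper.}
Section~\ref{sec:functions} derives Theorems~\ref{thm:functions} and~\ref{thm:separation} from
Theorem~\ref{thm:main}. Section~\ref{sec:general} describes strategies as operators, states the two
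technical theorems, and proves Theorem~\ref{thm:main} from them. The square roots are constructed in
Section~\ref{sec:roots}, with one analytic lemma left to Appendix~\ref{app:approx}. The invariance
principle is proved in Section~\ref{sec:invariance}.

\section{Boolean Functions}\label{sec:functions}

\begin{proof}[Proof of Theorem~\ref{thm:functions}]
Apply Theorem~\ref{thm:main} with $\ell=1$ and $\delta=1/12$ to an optimal protocol of cost $c$. We get
an unassisted protocol of cost $O_\Psi(rc^6)$ and error at most $5/12$. A majority vote over a constant
number of parallel runs restores error $1/3$ without adding messages. We may assume $r\le c$, and $r=1$
in the one-way case. The last assertion follows from Proposition~\ref{prop:basic}.
\end{proof}

The separation uses the following result.

\begin{theorem}[\cite{AKLN26}]\label{thm:akln}
There are total functions $f_n\colon\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ that can be computed with
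$O(\log n)$ bits of one-way classical communication and prior entanglement, but need $\Omega(n^{1/3})$
qubits of one-way communication without entanglement.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
Take $f_n$ from Theorem~\ref{thm:akln}. By Newman's argument~\cite{New91}, public coins can be replaced
by an $O(\log n)$-bit seed that Alice includes in her message. So $\Qc_\ow(f_n)=\Omega(n^{1/3})$ also
with public coins. If $c=\Qc^\Psi_\ow(f_n)$, then Theorem~\ref{thm:main} gives
$(c/(1-\rho))^6\log(2/\lambda)=\Omega(n^{1/3})$, as in the previous proof.
\end{proof}

\section{General connection between noisy entanglement and quantum communication}\label{sec:general}

This section proves Theorem~\ref{thm:main}, assuming two theorems that are stated in
Section~\ref{ssec:poly}.

\subsection{Communication Strategies: Operators and Inner Products}\label{ssec:strategies}

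We first make the messages classical. Let $\Psi_0$ be an EPR pair depolarized with probability $1/10$.
It has $\rho(\Psi_0)=9/10$, and it is Bell-diagonal with entropy less than $1$. The one-way hashing
protocol of~\cite{BDSW96} therefore turns $O(c+\log(1/\delta))$ copies of $\Psi_0$ into a state within
trace distance $\delta/2$ of $c$ EPR pairs, using one message of $O(c+\log(1/\delta))$ bits. The first
speaker adds these bits to the first message, and all qubits are then teleported. This replaces $\Psi$
by $\Psi\otimes\Psi_0$, which changes $1-\rho$ and $\lambda$ by at most constant factors.

So from now on the messages are classical, we write $\Psi$ for the new state, and we aim for error
$\delta/2$. We append the output to the transcript, as bits that are ``spoken'' by the last recipient
but not sent. The transcript then has $k=O(c+\ell+\log(1/\delta))$ bits. We condition on the public
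coins of the given protocol, which the simulation shares, and we let $N$ be the number of copies of
$\Psi$.

\begin{fact}\label{fact:operators}
Fix the inputs. For each $w\in\{0,1\}^{\le k}$ there are operators $0\le S_w\le I$ on $A^{\otimes N}$
and $0\le T_w\le I$ on $B^{\otimes N}$, depending only on Alice's and Bob's input respectively, with
the following properties.
\begin{enumerate}
\item The transcript begins with $w$ with probability $p(w)=\tr\big(\Psi^{\otimes N}(S_w\otimes T_w)\big)$.
\item For the empty string, $S_\emptyset=I$ and $T_\emptyset=I$.
\item If Alice speaks after $w$, then $S_w=S_{w0}+S_{w1}$ and $T_{w0}=T_{w1}=T_w$. The symmetric
statement holds if Bob speaks.
\end{enumerate}
\end{fact}

\noindent Indeed, let $K_w$ be the product of Alice's Kraus operators along $w$, where she keeps all
her ancillas, and put $S_w=K_w^*K_w$. Define $T_w$ likewise.

\subsection{Passing to a pure state}\label{ssec:pure}

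Fix a purification $\varphi\in A\otimes B\otimes E$ of $\Psi$ with $\dim E\le\dim A\cdot\dim B$. Let
$A'\subseteq A\otimes E$ be the support of the reduced state of $\varphi$ on $A\otimes E$, and let
$V\colon A'\to A\otimes E$ be the inclusion. Define $B'\subseteq B\otimes E$ in the same way. Then
$\varphi$ is a pure state of full Schmidt rank both in $A\otimes B'$ and in $A'\otimes B$. Let
$\sigma_0$ and $\sigma_1$ be its marginals on $A$ and on $A'$. They have the spectra of $\Psi_A$ and
$\Psi_B$.

A \emph{site} consists of two copies of $\varphi$, which we call slots. Slot $0$ is split as
$A\otimes B'$ and slot $1$ as $A'\otimes B$. Thus a site is in a pure state $\chi\in X\otimes Y$, where
Alice's part is $X=A\otimes A'$ and Bob's is $Y=B'\otimes B$. Alice's marginal is
$\sigma=\sigma_0\otimes\sigma_1$, and its eigenvalues are at least $\lambda^2$.

Take $N$ sites and a set $Z\subseteq[N]$. At site $j$, the \emph{active} slot is slot $1$ if $j\in Z$
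and slot $0$ otherwise. For an operator $S$ on $A^{\otimes N}$ put
\[
S^Z=V_Z^*\,(S\otimes I_{E^{\otimes Z}})\,V_Z ,
\]
where $V_Z$ applies $V$ at the sites in $Z$. This operator acts on Alice's active slots, and we extend
it by the identity on the idle ones. Define $T^Z$ for Bob in the same way, using the inclusion of $B'$
at the sites outside $Z$. Since every active slot holds a purification of $\Psi$, we have for every $Z$
\begin{equation}\label{eq:pure}
\bra{\chi^{\otimes N}}S^Z\otimes T^Z\ket{\chi^{\otimes N}}=\tr\big(\Psi^{\otimes N}(S\otimes T)\big).
\end{equation}
We will choose $Z$ uniformly at random. In effect, each player is then responsible for the noise on a
random half of the pairs.

\subsection{Background on low-degree maps}\label{ssec:poly}

Let $G$ be a linear map, and $F$ an operator, on a space that carries a positive definite state $\tau$.
On $N$ of Alice's sites this state is $\sigma^{\otimes N}$, and similarly for Bob. Define
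\[
\wn{G}_2=\norm{G\tau^{1/2}}_2,\qquad \wn{G}_4=\norm{G\tau^{1/4}}_4,\qquad
\kms{F}=\norm{\tau^{1/4}F\tau^{1/4}}_2 .
\]
H\"older's inequality gives
\begin{equation}\label{eq:holder}
\wn G_2\le\wn G_4\le\norm G_\infty,\qquad \kms F\le\norm F_\infty,\qquad
\kms{G^*H}\le\wn G_4\wn H_4,\qquad \kms{G^*G}=\wn G_4^2 .
\end{equation}
In Schmidt bases, the vector $(G\otimes H)\chi^{\otimes N}$ is the matrix $G\tau^{1/2}H^{\mathsf T}$.
So if $G,F$ act on Alice's side and $H,F'$ on Bob's, then
\begin{equation}\label{eq:joint}
\norm{(G\otimes H)\chi^{\otimes N}}\le\wn G_4\wn H_4,\qquad
\big\lvert\bra{\chi^{\otimes N}}F\otimes F'\ket{\chi^{\otimes N}}\big\rvert\le\kms F\kms{F'} .
\end{equation}

Our square roots will map into a slightly larger space. Let $\hat X=A\otimes(A\otimes E)$ and let
$\iota=I_A\otimes V\colon X\to\hat X$. Define $\hat Y$ and $\iota'\colon Y\to\hat Y$ analogously. Since
$\dim A,\dim B\le1/\lambda$, we have $\dim X\le\lambda^{-2}$ and $\dim\hat X\le\lambda^{-4}$, and the
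same for Bob.

\begin{definition}[Polynomials]
Let $\cE$ be a Hilbert space. A map $P\colon X^{\otimes N}\to\hat X^{\otimes N}\otimes\cE$ is a
\emph{polynomial of degree at most $D$} if it is a sum of maps $G_1\otimes\dots\otimes G_N\otimes e$
with $e\in\cE$, in each of which all but at most $D$ of the $G_j$ equal $\iota$. Bob's polynomials are
defined with $\iota'$.
\end{definition}

The first technical theorem provides square roots with exponentially small error.

\begin{theorem}[Low-degree square roots]\label{thm:roots}
For every integer $m\ge1$ there is $D=O\big((m/(1-\rho))^3\big)$ such that the following holds for all
$N$. For every operator $0\le S\le I$ on $A^{\otimes N}$ there are polynomials $P(Z)$, $Z\subseteq[N]$,
of degree at most $D$ such that, for a uniformly random $Z$,
\[
\E\,\wn{P(Z)}_4^4\le16\qquad\text{and}\qquad
\Big(\E\,\kms{P(Z)^*P(Z)-S^Z}^2\Big)^{1/2}\le4\cdot2^{-m}.
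\]
The space $\cE$ depends only on $N$ and $m$. The same statement holds for Bob.
\end{theorem}

The second one reduces the number of sites. It concerns two forms, defined for any number $n$ of sites.
With $\tau=\sigma^{\otimes n}$, they are
\[
\Gamma_1(P_1,\dots,P_4)=\tr\big(\tau^{1/2}P_1^*P_2\,\tau^{1/2}P_3^*P_4\big),\qquad
\Gamma_2(P_1,\dots,P_4)=\bra{\chi^{\otimes n}}P_1^*P_2\otimes P_3^*P_4\ket{\chi^{\otimes n}} .
\]
In $\Gamma_1$ all four polynomials are Alice's (or all are Bob's, with his marginal). In $\Gamma_2$ the
first two are Alice's and the last two are Bob's.

\begin{theorem}[Invariance principle]\label{thm:invariance}
Let $N,M,D\ge1$. For each $h\colon[N]\to[M]$ there is a linear map $\Phi_h$ that takes either player's
polynomials of degree at most $D$ on $N$ sites to polynomials of degree at most $D$ on $M$ sites. It
sends $\iota^{\otimes N}\otimes e$ to $\iota^{\otimes M}\otimes e$, and likewise for $\iota'$. For a
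uniformly random $h$ and $\Gamma\in\{\Gamma_1,\Gamma_2\}$,
\[
\big\lvert\E_h\,\Gamma(\Phi_hP_1,\dots,\Phi_hP_4)-\Gamma(P_1,\dots,P_4)\big\rvert
\le\frac{(2/\lambda)^{22D}}{M}\prod_{i=1}^4\wn{P_i}_2 .
\]
\end{theorem}

Finally, the next lemma lets us round an approximate strategy to an exact one.

\begin{lemma}[Rounding]\label{lem:round}
Let $L\colon H_0\to H_1$ and $L^+\colon H_0\to H_2$, where $\dim H_0\le\dim H_1\le\dim H_2$ and $H_0$
carries a positive definite state $\tau$. There is an isometry $U\colon H_1\to H_2$ with
$\wn{UL-L^+}_4\le\kms{L^*L-(L^+)^*L^+}^{1/2}$.
\end{lemma}

\begin{proof}
Take polar decompositions $L\tau^{1/4}=WF^{1/2}$ and $L^+\tau^{1/4}=W_+F_+^{1/2}$, where $W,W_+$ are
isometries, $F=\tau^{1/4}L^*L\tau^{1/4}$ and $F_+=\tau^{1/4}(L^+)^*L^+\tau^{1/4}$. Choose an isometry
$U$ with $UW=W_+$. Then $\wn{UL-L^+}_4=\norm{F^{1/2}-F_+^{1/2}}_4$. For positive operators,
$\norm{F^{1/2}-F_+^{1/2}}\le\norm{\,\lvert F-F_+\rvert^{1/2}}$ in every unitarily invariant
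norm~\cite{And88}. For the $4$-norm the right side is $\norm{F-F_+}_2^{1/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $m$ be the least integer for which $\eps=4\cdot2^{-m}$ satisfies $48k\,2^k\sqrt\eps\le\delta/2$.
Then $m=O(k+\log(1/\delta))$. Take $D\ge m$ from Theorem~\ref{thm:roots}, and let
$M=\lceil(2/\lambda)^{22D}\eps^{-2}\rceil$. Thus $\log M=O(D\log(2/\lambda))$.

\paragraph{The approximate strategies.}
The public coins choose $Z\subseteq[N]$ and $h\colon[N]\to[M]$ uniformly and independently. All
expectations below are over $Z$ and $h$. Alice applies Theorem~\ref{thm:roots} to each $S_w$ and gets a
polynomial $P_w=P_w(Z)$. She uses the same polynomial for equal operators, and for the operator $I$ she
uses $\iota^{\otimes N}\otimes e$ with a fixed unit vector $e$. She then sets $L_w=\Phi_hP_w$. Bob gets
$P'_w$ and $R_w=\Phi_hP'_w$ from $T_w$ in the same way. Put
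\[
v_w=(L_w\otimes R_w)\,\chi^{\otimes M}.
\]
If Alice speaks after $w$, then $R_{w0}=R_{w1}=R_w$, and we define her defect by
\[
\gamma_w=\kms{L_w^*L_w-L_{w0}^*L_{w0}-L_{w1}^*L_{w1}} .
\]
If Bob speaks, $\gamma_w$ is defined with $R$ in place of $L$.

\begin{claim}\label{claim:moments}
For all $w$ we have \textup{(a)} $\E\wn{L_w}_4^4\le32$ and $\E\wn{R_w}_4^4\le32$, \textup{(b)}
$\E\gamma_w^2\le153\eps^2$ if $\lvert w\rvert<k$, and \textup{(c)}
$\big\lvert\E\norm{v_w}^2-p(w)\big\rvert\le21\eps$.
\end{claim}

\begin{proof}
Consider the expectation of $\Gamma_1$ or $\Gamma_2$ evaluated on four of the polynomials $P_w,P'_w$.
By Theorem~\ref{thm:invariance}, the choice of $M$, the bound $\wn\cdot_2\le\wn\cdot_4$ and H\"older's
inequality over $Z$, applying $\Phi_h$ changes this expectation by at most $16\eps^2$.

Part (a) follows because $\wn L_4^4=\Gamma_1(L,L,L,L)$.

For (b), say Alice speaks. Since $S_w^Z=S_{w0}^Z+S_{w1}^Z$, the triangle inequality gives
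\[
\E\kms{P_w^*P_w-P_{w0}^*P_{w0}-P_{w1}^*P_{w1}}^2\le(3\eps)^2 .
\]
The square inside the expectation is a signed sum of nine values of $\Gamma_1$. Hence
$\E\gamma_w^2\le9\eps^2+9\cdot16\eps^2$.

For (c), note that $\norm{v_w}^2=\Gamma_2(L_w,L_w,R_w,R_w)$. By \eqref{eq:pure}, \eqref{eq:holder} and
\eqref{eq:joint},
\[
\lvert\Gamma_2(P_w,P_w,P'_w,P'_w)-p(w)\rvert\le
\kms{P_w^*P_w-S_w^Z}\,\wn{P'_w}_4^2+\kms{(P'_w)^*P'_w-T_w^Z}.
\]
By Cauchy--Schwarz the right side has expectation at most $4\eps+\eps$. Finally
$5\eps+16\eps^2\le21\eps$.
\end{proof}

\paragraph{The unassisted protocol.}
Let $\hat\chi=(\iota\otimes\iota')\chi$. Let $\cF\subseteq(\hat X\otimes\hat Y)^{\otimes M}$ be the
span of the product vectors that equal $\hat\chi$ at all but at most $2D$ sites, and let $\Pi$ be the
projection onto $\cF$. Then
\[
\log\dim\cF\le2D\log(M\lambda^{-8})=O\big(D^2\log(2/\lambda)\big).
\]
Both $L_w$ and $R_w$ have degree at most $D$, so $\Pi v_w=v_w$ for every $w$.

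Each player keeps a private register $\cE$, initially in the state $e$. The \emph{whole} system
$(\hat X\otimes\hat Y)^{\otimes M}$ is held by the current speaker. The first speaker prepares it in
the state $\hat\chi^{\otimes M}$, so the initial state is $v_\emptyset$. Suppose that the transcript so
far is $w$ and that Alice speaks next; Bob's steps are symmetric.
\begin{enumerate}
\item Alice applies Lemma~\ref{lem:round} to $L_w$ and
$L_w^+=L_{w0}\otimes\ket0+L_{w1}\otimes\ket1$. This gives an isometry $U_w$ from
$\hat X^{\otimes M}\otimes\cE$ to $\hat X^{\otimes M}\otimes\cE\otimes\C^2$ with
$\wn{U_wL_w-L_w^+}_4\le\gamma_w^{1/2}$. It depends only on her input, on $w$ and on the public coins.
\item She applies $U_w$ and measures the new qubit. The outcome is the next bit of the transcript.
\item She measures $\{\Pi,I-\Pi\}$. On the second outcome the players abort and output anything.
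\end{enumerate}
At the end of a turn the system lies in $\cF$. The speaker encodes it into $\lceil\log\dim\cF\rceil$
qubits and sends it, with the new transcript bits and a flag for aborting. The bits of the final turn
are the output, and nothing is sent after them. So there are $r$ messages in the original order. Since
$D=O((m/(1-\rho))^3)$, each has the length claimed in the theorem.

\paragraph{Correctness.}
Let $u_w$ be the unnormalized state of the new protocol when it has produced $w$ without aborting. This
happens with probability $p'(w)=\E\norm{u_w}^2$. We have $u_\emptyset=v_\emptyset$. If Alice speaks
after $w$, then $u_{wb}=\Pi\bra bU_wu_w$ and $v_{wb}=\Pi\bra b(L_w^+\otimes R_w)\chi^{\otimes M}$.
Therefore \eqref{eq:joint} gives
\[
\norm{u_{wb}-v_{wb}}\le\norm{u_w-v_w}+\norm{((U_wL_w-L_w^+)\otimes R_w)\chi^{\otimes M}}
\le\norm{u_w-v_w}+\gamma_w^{1/2}\wn{R_w}_4 .
\]
By Cauchy--Schwarz and Claim~\ref{claim:moments}, the root mean square of the last term is at most
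\[
\big(\E\gamma_w^2\cdot\E\wn{R_w}_4^4\big)^{1/4}\le(153\cdot32)^{1/4}\sqrt\eps\le9\sqrt\eps .
\]
The same holds when Bob speaks. So $(\E\norm{u_w-v_w}^2)^{1/2}\le9k\sqrt\eps$ for every
$w\in\{0,1\}^k$. We also have $\E\norm{u_w}^2\le1$ and $\E\norm{v_w}^2\le1+21\eps\le4$. Hence
\[
\lvert p'(w)-p(w)\rvert\le9k\sqrt\eps\,(1+2)+21\eps\le48k\sqrt\eps .
\]
Summing over $w$ gives $\sum_w\lvert p'(w)-p(w)\rvert\le\delta/2$. The probability of aborting is
$1-\sum_wp'(w)$, which is also at most $\delta/2$. So the two transcripts are within total variation
distance $\delta/2$. Adding the error from Section~\ref{ssec:strategies} completes the proof. \qed

\section{Low-degree square roots}\label{sec:roots}

Here we prove Theorem~\ref{thm:roots} for Alice. Bob's case follows by exchanging the players and
complementing $Z$. We work on the active slots only. Tensoring with $I_A$ or $V$ on the idle slots
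changes neither degrees nor any of the norms involved.

\subsection{Dividing the noise into small doses}

Define $\Lambda\colon\cL(A)\to\cL(A')$ by $\Lambda(a)=V^*(a\otimes I_E)V$. This map is unital and
completely positive, and $\tr(\sigma_1\Lambda(a))=\tr(\sigma_0a)$. The next lemma is the only place
where we use that $\Psi$ is noisy. The norms in it are weighted by $\sigma_0$ on $A$ and by $\sigma_1$
on $A'$.

\begin{lemma}\label{lem:contract}
If $\tr(\sigma_0a)=0$, then $\wn{\Lambda(a)}_2\le\rho\wn a_2$.
\end{lemma}

\begin{proof}
The quantity $\wn{\Lambda(a)}_2$ is the length of the projection of $a\varphi$ onto $A'\otimes B$.
Since $\varphi$ has full Schmidt rank there, $A'\otimes B=\{b\varphi:b\in\cL(B)\}$. So
$\wn{\Lambda(a)}_2$ is the maximum of $\lvert\langle b\varphi,a\varphi\rangle\rvert
=\lvert\tr(\Psi(a\otimes b^*))\rvert$ over $b$ with $\norm{b\varphi}\le1$. Subtracting
$\tr(\Psi_Bb)I$ from $b$ preserves the inner product and does not increase $\norm{b\varphi}$. The
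definition of $\rho$ now applies.
\end{proof}

The map $\Lambda$ need not be a composition of many weak noise maps on $\cL(A)$. We divide it instead
by recording, in a classical flag, whether it has been applied yet. Let $\cM=\cL(A)\oplus\cL(A')$, with
elements $a=(a_0,a_1)$. For $1/4\le p\le1/2$ define a state and a norm on $\cM$ by
\[
\omega_p(a)=(1-p)\tr(\sigma_0a_0)+p\tr(\sigma_1a_1),\qquad\norm a_{(p)}^2=\omega_p(a^*a).
\]
For $p\le q$ define
\[
\cS_{p,q}(a_0,a_1)=\Big(a_0,\ \frac pq\,a_1+\Big(1-\frac pq\Big)\Lambda(a_0)\Big).
\]
These maps are unital and completely positive. Direct substitution shows that
$\omega_q\circ\cS_{p,q}=\omega_p$, that $\cS_{q,q'}\circ\cS_{p,q}=\cS_{p,q'}$, and that $\cS_{p,q}$
fixes every element of the form $(a_0,\Lambda(a_0))$.

\begin{lemma}\label{lem:dose}
Let $1/4\le p<q\le1/2$ and $\Delta=q-p$. If $\omega_p(a)=0$, then
$\norm{\cS_{p,q}(a)}_{(q)}\le e^{-\Delta(1-\rho^2)/4}\norm a_{(p)}$.
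\end{lemma}

\begin{proof}
Write $a_0=\mu I+a^\circ$ with $\tr(\sigma_0a^\circ)=0$, and put $b=a_1-\Lambda(a_0)$. Expanding the
norms, and then using Lemma~\ref{lem:contract} and $p/q\ge1/2$, we get
\[
\norm a_{(p)}^2-\norm{\cS_{p,q}(a)}_{(q)}^2
=\Delta\big(\wn{a_0}_2^2-\wn{\Lambda(a_0)}_2^2\big)+\frac{p\Delta}q\wn b_2^2
\ge\frac{\Delta(1-\rho^2)}2\big(2\wn{a^\circ}_2^2+\wn b_2^2\big).
\]
On the other hand, $a$ has mean zero, so
\[
\norm a_{(p)}^2\le\norm{a-\mu I}_{(p)}^2=(1-p)\wn{a^\circ}_2^2+p\wn{\Lambda(a^\circ)+b}_2^2
\le2\wn{a^\circ}_2^2+\wn b_2^2 .
\]
Thus $\norm{\cS_{p,q}(a)}_{(q)}^2\le(1-\Delta(1-\rho^2)/2)\norm a_{(p)}^2$.
\end{proof}

\subsection{Peeling off squares}

An element $F$ of $\cM^{\otimes N}$ is a family of operators $F(Z)$, one for each $Z\subseteq[N]$,
where $F(Z)$ acts on the slots that are active for $Z$. Under $\omega_{1/2}^{\otimes N}$ the set $Z$ is
uniform. For $0\le t\le m$ let $p_t=1/4+t/(4m)$, and abbreviate
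$\cS_{t\to t'}=\cS_{p_t,p_{t'}}^{\otimes N}$. Explicitly,
\begin{equation}\label{eq:explicit}
(\cS_{t\to m}F)(Z)=\sum_{W\subseteq Z}\pi_t(W\mid Z)\;
V_{Z\setminus W}^*\big(F(W)\otimes I_{E^{\otimes(Z\setminus W)}}\big)V_{Z\setminus W},
\end{equation}
where $\pi_t(\cdot\mid Z)$ keeps each element of $Z$ independently with probability $2p_t$.

Let $F_0(Z)=S^Z$. Then $0\le F_0\le I$ and $\cS_{0\to m}F_0=F_0$. For $t=1,\dots,m$ define
\[
f_t=\cS_{t-1\to t}F_{t-1},\qquad g_t=2^{t-1}f_t,\qquad F_t=f_t-g_t^2 .
\]

\begin{lemma}\label{lem:peel}
We have $0\le F_t\le4^{-t}I$ for all $t$, and $F_0=\sum_{t=1}^m\cS_{t\to m}(g_t^2)+F_m$.
\end{lemma}

\begin{proof}
Suppose $0\le F_{t-1}\le4^{1-t}I$. The same bounds hold for $f_t$, since $\cS_{t-1\to t}$ is positive
and unital. The function $x-4^{t-1}x^2$ maps $[0,4^{1-t}]$ into $[0,4^{-t}]$, which gives the bounds on
$F_t$. For the identity, note that
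\[
\cS_{t-1\to m}F_{t-1}=\cS_{t\to m}f_t=\cS_{t\to m}F_t+\cS_{t\to m}(g_t^2),
\]
and sum over $t$.
\end{proof}

\subsection{Putting things together and proof of Theorem~\ref{thm:roots}}

It remains to replace the $g_t$ by polynomials. Truncating them would give a good approximation in
$\wn\cdot_2$, but we need one in $\wn\cdot_4$. For this we use the next lemma, which is proved in
Appendix~\ref{app:approx}.

\begin{lemma}\label{lem:approx}
Let $H(\zeta)=\sum_jH_j\zeta^j$ be a polynomial in $\zeta\in\C$ whose coefficients are linear maps on a
space with a positive definite state. Let $0<\eta\le1$ and $\beta=(\eta/204)^2$. Suppose that
$\norm{H(\zeta)}_\infty\le2$ for $\zeta\in[0,1]$ and that $\wn{H(\zeta)}_2\le2$ for
$\lvert\zeta\rvert\le e^\eta$. Then for every $D$ there is a linear combination $P$ of $H_0,\dots,H_D$
with $\wn{H(1)-P}_4\le2e^{-\beta D}/\beta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:roots}]
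Let $\eta=(1-\rho^2)/(16m)$. For $\zeta\in\C$ and $1\le t\le m$, define a map on $\cM$ and an element
of $\cM^{\otimes N}$ by
\[
\cS_{t,\zeta}(a)=(1-\zeta)\,\omega_{p_{t-1}}(a)\,I+\zeta\,\cS_{p_{t-1},p_t}(a),\qquad
g_{t,\zeta}=2^{t-1}\,\cS_{t,\zeta}^{\otimes N}(F_{t-1}).
\]
Then $g_{t,1}=g_t$, and we have three further properties.
\begin{enumerate}
\item If $\zeta\in[0,1]$, then $\cS_{t,\zeta}$ is unital and completely positive. By
Lemma~\ref{lem:peel}, $\norm{g_{t,\zeta}}_\infty\le2^{1-t}$.
\item If $\lvert\zeta\rvert\le e^\eta$, then $\cS_{t,\zeta}$ is a contraction from
$\norm\cdot_{(p_{t-1})}$ to $\norm\cdot_{(p_t)}$. Indeed, it fixes $I$ and preserves mean zero, and on
elements of mean zero Lemma~\ref{lem:dose} applies with $\Delta=1/(4m)$. Tensor powers of Hilbert space
contractions are contractions, so $\omega_{p_t}^{\otimes N}(g_{t,\zeta}^*g_{t,\zeta})\le4^{1-t}$.
\item The coefficient of $\zeta^j$ in $g_{t,\zeta}$ is a sum of terms that are the identity at all but
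$j$ sites.
\end{enumerate}
Let $\cE$ have an orthonormal basis $\ket{t,W}$ indexed by $t\in[m]$ and $W\subseteq[N]$. Define
\[
G_\zeta(Z)=\sum_{t=1}^m\sum_{W\subseteq Z}\sqrt{\pi_t(W\mid Z)}\;
V_W\big(g_{t,\zeta}(W)\otimes I_{E^{\otimes(Z\setminus W)}}\big)V_{Z\setminus W}\otimes\ket{t,W}.
\]
By \eqref{eq:explicit},
\begin{equation}\label{eq:gram}
G_\zeta^*G_\zeta=\sum_{t=1}^m\cS_{t\to m}\big(g_{t,\zeta}^*g_{t,\zeta}\big).
\end{equation}
A term of $g_{t,\zeta}(W)$ that is the identity at a site contributes $V$ at that site if it lies in
$Z$, and $I_A$ otherwise. So by property 3, the coefficient of $\zeta^j$ in $G_\zeta(Z)$ is a
polynomial of degree at most $j$.

Regard $H(\zeta)=\bigoplus_ZG_\zeta(Z)$ as a single map, whose domain carries the state
$\omega_{1/2}^{\otimes N}$. For such block-diagonal maps, the quantities $\wn\cdot_2^2$,
$\wn\cdot_4^4$ and $\kms\cdot^2$ are the averages of their values on the blocks, for uniform $Z$.
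Properties 1 and 2 and \eqref{eq:gram} show that $H$ satisfies the hypotheses of
Lemma~\ref{lem:approx}, because $\sum_t4^{1-t}\le4/3$. Take
\[
D=\big\lceil\beta^{-1}\ln(2^{m+1}/\beta)\big\rceil=O\big((m/(1-\rho))^3\big).
\]
The lemma gives $P=\bigoplus_ZP(Z)$, with every $P(Z)$ of degree at most $D$ and
$\wn{H(1)-P}_4\le2^{-m}$.

By Lemma~\ref{lem:peel} and \eqref{eq:gram}, we have $H(1)^*H(1)=F_0-F_m\le I$. Hence
$\wn{H(1)}_4\le1$ and $\wn P_4\le2$. Finally, by \eqref{eq:holder},
\[
\kms{P^*P-F_0}\le\wn{P-H(1)}_4\big(\wn P_4+\wn{H(1)}_4\big)+\norm{F_m}_\infty
\le3\cdot2^{-m}+4^{-m}\le4\cdot2^{-m}. \qedhere
\]
\end{proof}

\section{An invariance principle for shared states}\label{sec:invariance}

Here we prove Theorem~\ref{thm:invariance}. Choose a basis $e_0=\iota,e_1,\dots,e_s$ of the linear maps
$X\to\hat X$ that is orthonormal for the inner product $\tr(\sigma G^*H)$. Then $s\le\lambda^{-6}$.
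Also $\norm{e_i}_\infty\le1/\lambda$, since $\sigma\ge\lambda^2I$. Bob chooses a basis in the same way.
For a multi-index $\alpha\in\{0,\dots,s\}^N$ let $e_\alpha=\bigotimes_je_{\alpha(j)}$ and
$\supp\alpha=\{j:\alpha(j)\ne0\}$. A polynomial of degree at most $D$ has a unique expansion
\[
P=\sum_{\lvert\supp\alpha\rvert\le D}e_\alpha\otimes\hat P(\alpha),\qquad \hat P(\alpha)\in\cE,
\qquad\text{and}\qquad\wn P_2^2=\sum_\alpha\norm{\hat P(\alpha)}^2 .
\]
Both forms factor over the sites. That is,
\begin{align*}
\Gamma(P_1,\dots,P_4)&=\sum_{\alpha_1,\dots,\alpha_4}
\langle\hat P_1(\alpha_1),\hat P_2(\alpha_2)\rangle\langle\hat P_3(\alpha_3),\hat P_4(\alpha_4)\rangle\,
\Gamma(e_{\alpha_1},\dots,e_{\alpha_4}),\\
\Gamma(e_{\alpha_1},\dots,e_{\alpha_4})&=\prod_jq\big(\alpha_1(j),\dots,\alpha_4(j)\big),
\end{align*}
where $q$ is the value of $\Gamma$ on the basis maps of one site. We use three properties of $q$.
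First, $q(0,0,0,0)=1$. Second, $q=0$ when exactly one of its arguments is nonzero, by orthogonality to
$e_0$. Third, $\lvert q\rvert\le\lambda^{-n}$ when $n$ of its arguments are nonzero.

\begin{definition}[The hash]
For an injection $\kappa\colon\supp\alpha\to[M]$, let $\kappa\alpha\in\{0,\dots,s\}^M$ have the entry
$\alpha(j)$ at position $\kappa(j)$, and zeros elsewhere. Define
\[
\Phi_h(e_\alpha)=\sum_{\kappa\text{ injective}}\ \prod_{j\in\supp\alpha}
\Big(\mathbf 1[h(j)=\kappa(j)]-\frac1M\Big)\,e_{\kappa\alpha},
\]
and extend $\Phi_h$ linearly, leaving the coefficients in $\cE$ unchanged.
\end{definition}

This map does not increase the degree, and it sends $\iota^{\otimes N}$ to $\iota^{\otimes M}$. The
usual way to center a hash is with random signs, but signs would cancel the terms in which a site
occurs three times. This is why we subtract $1/M$ instead.

Call a tuple $(\alpha_1,\dots,\alpha_4)$ \emph{lonely} if some site lies in exactly one of the four
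supports. We compare the two sides of the theorem one tuple at a time.

\begin{lemma}\label{lem:tuple}
Let the supports of $\alpha_1,\dots,\alpha_4$ have size at most $D$. The difference
\[
\E_h\,\Gamma(\Phi_he_{\alpha_1},\dots,\Phi_he_{\alpha_4})-\Gamma(e_{\alpha_1},\dots,e_{\alpha_4})
\]
is zero if the tuple is lonely. Otherwise its absolute value is at most $64D^2(2/\lambda)^{4D}/M$.
\end{lemma}

\begin{proof}
Suppose that site $j$ lies in exactly one support. The second term vanishes by the second property of
$q$. The expression inside the expectation is linear in the vector
$(\mathbf 1[h(j)=i]-1/M)_{i\in[M]}$. This vector has mean zero and is independent of the other values
of $h$, so the first term vanishes too.

In general, there are at most $4D$ pairs $(i,j)$ with $j\in\supp\alpha_i$. Expand the products in the
definition of $\Phi_h$, and let $J$ be the set of pairs at which the term $-1/M$ is chosen. This gives
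\[
\E_h\,\Gamma(\Phi_he_{\alpha_1},\dots,\Phi_he_{\alpha_4})=\sum_J(-1)^{\lvert J\rvert}\,
\E\Big[\mathbf 1[\text{all $\kappa_i$ are injective}]\;
\Gamma(e_{\kappa_1\alpha_1},\dots,e_{\kappa_4\alpha_4})\Big].
\]
Here $\kappa_i(j)=h(j)$ for $(i,j)\notin J$, while for $(i,j)\in J$ the value $\kappa_i(j)$ is a fresh
uniform element of $[M]$.

Fix $J$. The values of $h$ on the four supports and the fresh values form at most $8D$ independent
uniform elements of $[M]$. They are all distinct except with probability at most $32D^2/M$. Suppose
that they are distinct. If $J=\emptyset$, the sites have only been renamed, so the bracket equals
$\Gamma(e_{\alpha_1},\dots,e_{\alpha_4})$. If $J\ne\emptyset$, a fresh value is a site that lies in
exactly one support, so the bracket equals $0$. In all cases the bracket and
$\Gamma(e_{\alpha_1},\dots,e_{\alpha_4})$ have absolute value at most $\lambda^{-4D}$. So each of the
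at most $2^{4D}$ sets $J$ contributes an error of at most $2\lambda^{-4D}\cdot32D^2/M$.
\end{proof}

The number of tuples grows with $N$, but the total weight of those that matter does not.

\begin{lemma}\label{lem:count}
For polynomials $P_1,\dots,P_4$ of degree at most $D$,
\[
\sum_{(\alpha_1,\dots,\alpha_4)\text{ not lonely}}\ \prod_{i=1}^4\norm{\hat P_i(\alpha_i)}
\le3^{6D}\lambda^{-12D}\prod_{i=1}^4\wn{P_i}_2 .
\]
\end{lemma}

\begin{proof}
For $K\subseteq[N]$ let $a_i(K)=\sum_{\supp\alpha=K}\norm{\hat P_i(\alpha)}$. By Cauchy--Schwarz,
$\sum_Ka_i(K)^2\le\lambda^{-6D}\wn{P_i}_2^2$. Let $\xi_j=x_j+y_j+x_jy_j$, where the $x_j$ and $y_j$ are
independent uniform signs. The first four moments of $\xi_j$ are $0$, $3$, $6$ and $21$. Put
$A_i=\sum_Ka_i(K)\prod_{j\in K}\xi_j$. All coefficients are nonnegative, so the sum in the lemma is at
most $\E[A_1A_2A_3A_4]\le\prod_i(\E A_i^4)^{1/4}$.

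Each $A_i$ has degree at most $2D$ in the signs. Bonami's lemma states that $\E A^4\le9^d(\E A^2)^2$
for a polynomial $A$ of degree $d$ in uniform signs~\cite[Chapter 9]{OD14}. Hence
\[
(\E A_i^4)^{1/4}\le3^D(\E A_i^2)^{1/2}\le3^{3D/2}\lambda^{-3D}\wn{P_i}_2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariance}]
Expand both sides in the basis and bound the inner products of coefficients by the products of their
norms. By Lemmas~\ref{lem:tuple} and~\ref{lem:count}, the error is at most
\[
\frac{64D^2\cdot2^{4D}\cdot3^{6D}\cdot\lambda^{-16D}}{M}\prod_{i=1}^4\wn{P_i}_2 .
\]
The theorem follows since $64D^2\le2^{8D}$ and $2^4\cdot3^6<2^{14}$.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

An unlimited supply of noisy entanglement turns out to be worth no more, up to a polynomial, than the
ability to send qubits. The exponential savings that entanglement offers to one-way protocols therefore
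depend on the pairs being almost perfect. The reason is that noise lets the players work near their
initial state: without loss of generality, a short protocol disturbs only a few of the pairs, in
superposition.

The theorem is about short outputs, and some such restriction is needed. If both players may produce
long private outputs, then slightly noisy pairs win an $0.8$ fraction of $n$ parallel CHSH games with
no communication. An unassisted protocol needs $\Omega(n)$ qubits for this, by the concentration bound
of~\cite{Rao11} and the message-guessing argument of~\cite{HLM25}.

Several questions remain. We have not tried to optimize the exponent $7$, and we do not know the right
one. Is $\Qc(f)=O_\Psi(\Qc^\Psi(f))$? A linear bound is not ruled out by anything in this paper.

Our argument needs $\rho(\Psi)<1$. Pairs that suffer only phase errors have $\rho=1$, although they are
mixed. For computing functions, do they behave like noisy pairs or like perfect ones?

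Finally, our simulation sends qubits even when $\Psi$ is not distillable. It would be interesting to
know whether bound entangled states can give a superpolynomial advantage over public coins when the
messages are classical.

\appendix
\section{Proofs from Section~\ref{sec:roots}}\label{app:approx}

We prove Lemma~\ref{lem:approx}. We first bound $\wn{H(\zeta)}_4$ on a complex region that contains
both $0$ and $1$, and then map the unit disk into that region. We use the three-lines theorem for
Schatten norms in the following form (see, for instance,~\cite{Bei13b}).

\begin{fact}\label{fact:lines}
Let $\Theta$ be a bounded and continuous matrix-valued function on the strip $0\le\re z\le1$ that is
analytic in the interior. If $\norm{\Theta(it)}_\infty\le K$ and $\norm{\Theta(1+it)}_2\le K$ for all
real $t$, then $\norm{\Theta(1/2)}_4\le K$.
\end{fact}

\begin{claim}\label{claim:sector}
If $\re\xi\ge\lvert\im\xi\rvert$, then $\wn{H(e^{\eta/4-\xi})}_4\le2$.
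\end{claim}

\begin{proof}
Write $\xi=ae^{i\theta/2}$ with $a\ge0$ and $\lvert\theta\rvert\le\pi/2$. Let $\tau$ be the state on
the domain of $H$, and put
\[
\zeta(z)=\exp\big(\eta z^2-ae^{i\theta z}\big),\qquad\Theta(z)=H(\zeta(z))\,\tau^{z/2}.
\]
For $z=x+it$ in the strip, the exponent has real part $\eta(x^2-t^2)-ae^{-\theta t}\cos(\theta x)\le\eta$.
So $\lvert\zeta(z)\rvert\le e^\eta$. Hence $\Theta$ is bounded, and $\norm{\Theta(1+it)}_2\le2$. For
$z=it$ the exponent is real and at most $0$. So $\zeta(it)\in(0,1]$ and
$\norm{\Theta(it)}_\infty\le2$. Since $\zeta(1/2)=e^{\eta/4-\xi}$, Fact~\ref{fact:lines} gives the
claim.
\end{proof}

For $\lvert u\rvert<1$ write $v=1-u$, and define, with the principal square root,
\[
\psi(u)=e^{\eta/4}\,u\,\exp\big(v-50\sqrt v\big).
\]
This function is analytic in the unit disk, and $\psi(0)=0$. For $u\ne0$ we have
$\psi(u)=e^{\eta/4-\xi}$ with $\xi=50\sqrt v+y$, where $y=-\ln u-v$ and $\ln$ is the principal
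logarithm.

\begin{claim}\label{claim:map}
For $0<\lvert u\rvert<1$ we have $\re\xi\ge\lvert\im\xi\rvert$.
\end{claim}

\begin{proof}
Let $\phi$ be the absolute value of the argument of $v$. From $\lvert1-v\rvert<1$ we get
$\cos\phi\ge\lvert v\rvert/2$. Therefore
\[
\re\sqrt v-\lvert\im\sqrt v\rvert=\frac{\lvert v\rvert^{1/2}\cos\phi}{\cos(\phi/2)+\sin(\phi/2)}
\ge\frac{\lvert v\rvert^{3/2}}{2\sqrt2}.
\]
If $\lvert v\rvert\le1/2$, the series for $-\ln(1-v)$ gives $\lvert y\rvert\le\lvert v\rvert^2$. Then
$\re y-\lvert\im y\rvert\ge-\sqrt2\lvert v\rvert^2\ge-\lvert v\rvert^{3/2}$, and the claim holds. If
$\lvert v\rvert>1/2$, then $\re y\ge-2$ and $\lvert\im y\rvert\le\pi+1$. In this case
$50\lvert v\rvert^{3/2}/(2\sqrt2)\ge6.25>\pi+3$, and the claim holds again.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
By the two claims, and by continuity at $u=0$, we have $\wn{H(\psi(u))}_4\le2$ throughout the unit
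disk. Expand $H(\psi(u))=\sum_{n\ge0}B_nu^n$. Cauchy's estimate gives $\wn{B_n}_4\le2$. Since
$\psi(0)=0$, the coefficient $B_n$ is a linear combination of $H_0,\dots,H_n$.

On the real interval $[0,1)$ the function $\psi$ is real and continuous. It starts at $0$ and tends to
$e^{\eta/4}>1$. So $\psi(u_1)=1$ for some $u_1\in(0,1)$, and at this point $\xi=\eta/4$. Let
$v_1=1-u_1$. If $v_1\le1/2$, then $\eta/4\le50\sqrt{v_1}+v_1^2\le51\sqrt{v_1}$. So in every case
$v_1\ge(\eta/204)^2=\beta$. Now let $P=\sum_{n\le D}B_nu_1^n$. Then
\[
\wn{H(1)-P}_4\le2\sum_{n>D}u_1^n=\frac{2(1-v_1)^{D+1}}{v_1}\le\frac{2e^{-\beta D}}\beta . \qedhere
\]
\end{proof}

\end{document}
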